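# Source Coding with Actions at the Encoder Is Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study lossy compression of a memoryless source when the encoder, after observing a block, takes actions that affect the side information of the decoder. Single-letter solutions are known when the decoder takes the actions, when the reconstruction is lossless, and in the quadratic Gaussian case. The general problem has been open since the model was introduced. We prove that it has no computable solution: no algorithm approximates the rate-distortion function of a given finite instance to within any fixed number of bits. In particular, there is no single-letter or finite-letter formula with computable alphabet bounds. The minimum distortion in estimating the state of a discrete memoryless channel, when the transmitter knows the state noncausally, is also uncomputable. The proof constructs instances in which every good code must arrange the time indices into a finite system of permutations with prescribed local structure.

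## I. Introduction

The Wyner–Ziv theorem [1] gives the least rate at which a source can be described to a decoder that has side information. Permuter and Weissman [2] allowed the system to take actions that control this side information. Sabag, Permuter and Cohen [3] extended the model to distributed lossless coding and to networks, and obtained single-letter regions.

How far do such characterizations extend? Consider a sensor that records a block $X^n$ and then applies a control sequence $A^n$ to its environment. A remote unit observes the response $Y^n$, receives a message from the sensor, and estimates $X^n$. Since the actions depend on the whole block, $Y^n$ need not be i.i.d. This feature was identified in [3] as the obstacle to further converse proofs. For actions at the encoder, the lossless and Gaussian cases were solved in [2], while the general lossy case remained open even with a single decoder [4].

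In this paper we show that the obstacle cannot be removed. The rate-distortion function of this system is uncomputable, although the system is memoryless and has one encoder and one decoder.

At rate zero, the problem is that of conveying the state of a channel whose transmitter knows the state in advance. The Gaussian version was solved in [5], a list-decoding version in [6], and the causal and strictly causal versions in [7]. Our theorem settles the remaining noncausal problem in the negative. It also shows that the standard hybrid coding scheme [2], [8] is not optimal.

Whether single-letter solutions always exist is an old question [9]; see [10] for formalizations. Negative results are known for channels with memory [11], [12], and for problems in which the number of nodes or random variables is part of the input [13], [14]. Recent work has shown that particular single-letter inner bounds are not tight [15], [16], which does not exclude other formulas. We know of no earlier uncomputability result for a memoryless point-to-point rate-distortion problem.

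Our source of undecidability is the theorem on subgroup tests of Bowen, Chapman, Lubotzky and Vidick [17], [18], which builds on [19]. We also borrow three techniques: self-correction of linear functions [20], a dictatorship lemma in the spirit of [21], and random selection among many keys as in bounded-storage cryptography [22]. The construction and its converse are the contribution of this paper.

Section II defines the problem, Section III states the results, and Section IV gives two examples. Section V contains the construction and the proof of the main theorem. Section VI proves the coding theorem on which it rests, and Section VII concludes.

## II. Notation and Problem Definition

An *instance* $\mathcal I$ consists of finite alphabets, a rational pmf $P_X$, a rational channel $P_{Y|X,A}$, and a distortion measure $d:\mathcal X\times\hat{\mathcal X}\to\{0,1\}$. Actions are free of cost. The source $X^n$ is i.i.d., and
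$$p(y^n|x^n,a^n)=\prod_{i=1}^n p(y_i|x_i,a_i).$$
A $(2^{nR},n)$ code consists of a strategy $A^n=f(X^n)$, an index $T(X^n)\in\{1,\dots,2^{nR}\}$, and a decoder $\hat X^n=g(T,Y^n)$.

A pair $(R,D)$ is *achievable* if, for every $\epsilon>0$ and all large $n$, some $(2^{n(R+\epsilon)},n)$ code has expected average distortion at most $D+\epsilon$. The least achievable distortion and rate are denoted by $D_{\mathcal I}(R)$ and $R_{\mathcal I}(D)$. We call a time index a *letter*.

### A. Subgroup Tests

Let $\mathcal S$ be a finite nonempty set of generators. Let $\mathcal W$ be the set of reduced words in $\mathcal S^{\pm1}$ up to some positive length, including the empty word $1$, and let $m=|\mathcal W|$. A *test* assigns a rational score $\mathrm{sc}(\mathcal K)\in[0,1]$ to every $\mathcal K\subseteq\mathcal W$.

A *permutation model* is a finite set $\Omega$ with one permutation for each generator. Its value is the average over $x\in\Omega$ of $\mathrm{sc}(\{w\in\mathcal W:wx=x\})$. The *sofic value* $\mathrm{val}$ of the test is the supremum of the values of all models. In [17] a test is given as a distribution over finitely many challenges; our score is the probability of passing a random challenge.

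**Fact** ([17], [18]). No algorithm, given a test and a rational $\epsilon>0$, computes its sofic value to within $\epsilon$.

Enumerating models approximates $\mathrm{val}$ from below. Hence no algorithm, given a test and a rational $\beta$, halts exactly when $\mathrm{val}<\beta$.

### B. Types and Checks

Let $\kappa=m^2$ and $[\kappa]=\{1,\dots,\kappa\}$. A *type* is a map $t:\mathcal W\to[\kappa]$. Its *root* is the color $t(1)$, and its *slots* are the other colors in $t(\mathcal W)$. Its score is $\mathrm{sc}(\{w:t(w)=t(1)\})$. For a pmf $\pi$ on types, $\mathrm{sc}(\pi)$ is the expected score.

A *check* is a tuple $(w,s,c,c')$ with $s\in\{1\}\cup\mathcal S^{\pm1}$, $w,sw\in\mathcal W$ and $c,c'\in[\kappa]$. It is *thin* if $c=c'$ and *thick* otherwise. A type $t$

- *supplies* the check if $(t(1),t(s))=(c,c')$;
- *demands* the check if $(t(w),t(sw))=(c,c')$.

A pmf $\pi$ is *balanced* if each check is supplied and demanded with the same probability.

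Every model has a *separating* coloring by $[\kappa]$, meaning that the distinct points of each set $\mathcal Wx$ receive distinct colors. Indeed, each point conflicts with fewer than $m^2$ others, so greedy coloring works. The type of $x$ is then $t_x(w)=\mathrm{color}(wx)$. The point $x$ demands $(w,s,c,c')$ exactly when $wx$ supplies it. Thus the type distribution of the model is balanced, and its score is the value of the model.

## III. Main Results

**Theorem 1.** *Fix $R\ge0$. There is no algorithm that, given an instance $\mathcal I$ and a rational $D$, halts whenever $D_{\mathcal I}(R)>D$ and runs forever whenever $D_{\mathcal I}(0)\le D$.*

Thus no effective system of valid converse arguments can prove every true lower bound on the distortion.

**Corollary 1.** *For each fixed $R$, the function $\mathcal I\mapsto D_{\mathcal I}(R)$ is not computable. For each fixed $c$, no algorithm computes $R_{\mathcal I}(D)$ to within $c$ bits.*

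By a *finite-letter characterization* at rate $R$ we mean an algorithm that turns $(\mathcal I,D)$ into a finite system of constraints that is feasible exactly when $(R,D)$ is achievable. The unknown is a joint pmf on finite alphabets chosen by the algorithm. The constraints are non-strict rational polynomial inequalities in its probabilities and joint entropies. This covers the usual formulas with auxiliary variables, Markov conditions and cardinality bounds, at any computable number of letters.

**Corollary 2.** *No finite-letter characterization exists, at any rate.*

For example, hybrid coding achieves the minimum of $E\,d(X,\hat x(W,Y))$ over $P_{W,A|X}$ subject to $I(W;X)-I(W;Y)\le R$. The support lemma bounds the alphabet of $W$. Hence neither this scheme nor any fixed multi-letter extension of it is optimal for all instances.

Two related problems inherit the result. At $R=0$, regard $X$ as a channel state and $A$ as the channel input. Then $D_{\mathcal I}(0)$ is an endpoint of the capacity–distortion tradeoff with noncausal state information, so this tradeoff is uncomputable. Also, the lossy version of the helper problem proposed in [3], with actions at the encoder, reduces to our problem when the helper has rate $\log|\mathcal Y|$.

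Theorem 1 follows from a coding theorem for a family of instances.

**Theorem 2.** *Given a test, one can compute an integer $Q_0$ and, for each $Q\ge Q_0$ and each rational balanced $\pi$, an instance $\mathcal I(\pi,Q)$ with the following properties.*

1. *(Direct) If $\pi^*$ is the type distribution of a model with a separating coloring and $\|\pi-\pi^*\|_1\le1/Q$, then $D_{\mathcal I(\pi,Q)}(0)\le m/Q$.*
2. *(Converse) Fix $R$. If $D_{\mathcal I(\pi_Q,Q)}(R)\to0$ along a sequence $Q\to\infty$, then $\mathrm{val}\ge\limsup\mathrm{sc}(\pi_Q)$.*

## IV. Examples

The following examples illustrate the construction and are not used in the proofs. A *table* is a long vector of symbols from a vector space over a finite field of characteristic two. We write $\langle\theta,S\rangle$ for the linear combination of the entries of $S$ with coefficient vector $\theta$.

**Example 1.** Each source letter consists of a table $S$ and a secret symbol $M$. The action consists of a table $A$ and a symbol $U$. The channel outputs
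$$\langle\theta,A\rangle,\qquad U+\langle\mu,S\rangle,$$
together with the random vectors $\theta$ and $\mu$. The vector $\theta$ is binary, while $\mu$ is drawn over the full field. The decoder must produce $\langle e,S\rangle$ for some nonzero binary $e$, and $M+\langle\lambda,A\rangle$ for some $\lambda$.

Any permutation $\sigma$ of the letters gives a solution, apart from the rare event $\theta=0$. Set $A_i=S_{\sigma(i)}$ and $U_{\sigma(i)}=M_i$. The first output of $i$ serves $\sigma(i)$, and the second output of $\sigma(i)$ serves $i$.

The natural alternatives fail. Hiding $M$ inside $A$ spoils the first output. Using the first output as a digital channel leaves no way to cancel the mask $\langle\mu,S\rangle$. The converse shows that every good code contains a permutation.

**Example 2.** Let each letter hold three tables $A_a,A_b,A_c$, copied according to permutations $\sigma_a,\sigma_b,\sigma_c$. Add the output $U'+\langle\mu,S\rangle+\langle\nu,A_b\rangle$ and the requirement $M'+\langle\lambda,A_a\rangle+\langle\lambda',A_c\rangle$. If $\sigma_c=\sigma_b\sigma_a$, then the output of $\sigma_a(i)$ can serve $i$. Requirements of this kind test relations among the permutations.

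## V. Construction and Proof of Theorem 1

### A. The Instance $\mathcal I(\pi,Q)$

Let $k=2\kappa+1$, $q=2^k$ and $\mathbb G=\mathbb F_q^{Q^2}$. A *symbol* is an element of $\mathbb G$, and a *table* is an element of $\mathbb G^Q$.

We need invertible $Q\times Q$ matrices $G_1,\dots,G_\kappa$ over $\mathbb F_q$ with the following property.

> **(G)** For all subspaces $E_1,\dots,E_\kappa\subseteq\mathbb F_2^Q$ of dimension at most two, the $\mathbb F_q$-span of $\bigcup_cG_cE_c$ has dimension $\sum_c\dim E_c$.

Uniformly random matrices violate (G) with probability at most $2^{2\kappa Q}q^{2\kappa-Q}=q^{2\kappa}2^{-Q}$. They are all invertible with probability at least $4^{-\kappa}$. Suitable matrices therefore exist for all $Q$ beyond a computable $Q_0$, and exhaustive search finds them.

Number the checks $r=0,1,\dots$ with the thick checks first, and let $K_r=(m+1)^r$. A *label* is a pair $u=(r,j)$ with $1\le j\le K_r$. A letter has a *supply unit* with label $u$ if its type supplies check $r$, and a *demand unit* with label $u$ if its type demands $r$. The *colors* of the unit are the colors $c,c'$ of the check.

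**Source.** A source letter has the following independent components, all uniform except the first:

- a type $t\sim\pi$;
- a table $S$;
- a secret symbol $M_u$ for each label $u$;
- pads $Z_{p,c}\in\mathbb G^Q$ and passwords $P_p\in\mathbb G^{Q^2}$, for $p\in[Q^2]$ and $c\in[\kappa]$.

**Action.** An action consists of a table $A_c$ for each color and a symbol $U_u$ for each label.

**Channel.** The channel draws independent uniform *seeds* $\theta_c\in\mathbb F_2^Q$, $\mu_u,\nu_u\in\mathbb F_q^Q$ and $p\in[Q^2]$. It outputs the type, the seeds, and
$$\begin{aligned}
B_c&=\langle\theta_c,A_c\rangle&&\text{for each slot }c,\\
V_u&=U_u+\langle\mu_u,S\rangle+\langle\nu_u,A_{c'}\rangle&&\text{for each supply unit }u,\\
\Pi&=\big((A_c+Z_{p,c})_{c\in[\kappa]},\,P_p\big).
\end{aligned}$$
The last term of $V_u$ is omitted when the check is thin. We call $N_u=\langle\mu_u,S\rangle$ the *mask*, and we write $V_u^\circ=V_u-N_u$.

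**Distortion.** A reconstruction specifies an index $\hat p$, a nonzero *tag* $e_c\in\mathbb F_2^Q$ for each slot, and vectors $\lambda_{u,\gamma}\in\mathbb F_q^Q$ for each demand unit $u$ and each color $\gamma\in\{c,c'\}$ of that unit. It also specifies claimed values of
$$P_{\hat p},\qquad C_c=\langle G_ce_c,S\rangle,\qquad M_u+\sum_{\gamma\in\{c,c'\}}\langle\lambda_{u,\gamma},\tilde Z_{\hat p,\gamma}\rangle .$$
Here $\tilde Z_{\hat p,\gamma}$ is $Z_{\hat p,\gamma}$ if $\gamma$ is a slot, and $S$ if $\gamma$ is the root. Entries that are irrelevant to the type are ignored. The distortion is zero if all claims are correct, and one otherwise.

Define $\tilde A_\gamma$ in the same way, as $A_\gamma$ for a slot and $S$ for the root. If $\hat p=p$, then given $\Pi$ the last claim is equivalent to
$$F_u=M_u+\sum_{\gamma\in\{c,c'\}}\langle\lambda_{u,\gamma},\tilde A_\gamma\rangle .\tag{1}$$
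The pads and passwords serve only to express (1) through a distortion measure that does not depend on the action.

### B. Proof of Theorem 1 and Its Corollaries

Suppose that the algorithm in Theorem 1 exists, and fix a test and a rational $\beta$. The balanced pmfs form a rational polytope. For each $Q\ge Q_0$, compute a finite set $\mathcal P_Q$ of rational points of this polytope that is within $\ell_1$-distance $1/Q$ of each of its points.

In parallel over $Q$, run the algorithm on $(\mathcal I(\pi,Q),m/Q)$ for all $\pi\in\mathcal P_Q$ with $\mathrm{sc}(\pi)\ge\beta-1/Q$. Stop when all runs for some $Q$ have halted.

If $\mathrm{val}\ge\beta$, then for each $Q$ some model has value at least $\beta-1/(2Q)$. The point of $\mathcal P_Q$ nearest to its type distribution has score at least $\beta-1/Q$. By the direct part of Theorem 2, the corresponding run never halts.

If $\mathrm{val}<\beta$, the converse part shows that, for some $Q$, every tested instance has $D_{\mathcal I}(R)>m/Q$. All runs for this $Q$ halt.

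The procedure thus stops exactly when $\mathrm{val}<\beta$, contradicting Section II-A. This proves Theorem 1.

An algorithm computing $D_{\mathcal I}(R)$ would recognize the inequality $D_{\mathcal I}(R)>D$, which Theorem 1 forbids. Given an estimate of $R_{\mathcal I}(D)$ with error at most $c$, halting when the estimate exceeds $c$ would contradict Theorem 1 at $R=2c+1$. This proves Corollary 1.

Finally, the constraints of a finite-letter characterization are computable continuous functions on a simplex. By compactness, infeasibility is certified on a sufficiently fine grid. Searching for such a grid would contradict Theorem 1, which proves Corollary 2. ∎

## VI. Proof of Theorem 2

### A. Direct

Take $\lfloor n/|\Omega|\rfloor$ disjoint copies of the colored model. Assign letters to their points so that as many letters as possible have the type of their point. The assignment depends only on the type sequence, so the decoder knows it. The expected fraction of mismatched or unassigned letters is at most $1/(2Q)+o(1)$ as $n\to\infty$. These letters take arbitrary actions. We identify the assigned letters with their points.

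Let $y\ne x$ be a point of $\mathcal Wx$. In the slot $\mathrm{color}(y)$, the letter $x$ places the table $G_{\mathrm{color}(x)}^{\mathsf T}S_y$. The output of that slot is then $\langle G_{\mathrm{color}(x)}\theta,S_y\rangle$. Unless $\theta=0$, this is a correct claim for the slot $\mathrm{color}(x)$ of $y$. Since $\mathcal W$ is closed under inversion, every slot of $y$ is served in this way.

Suppose that $x$ has a demand unit $u$ for the check $(w,s,c,c')$. Then $wx$ has the supply unit $u$, and it sets $U_u$ equal to the secret $M_u$ of $x$. Its output $V_u$ is $M_u$ plus known linear combinations of the entries of $S_{wx}$ and $S_{swx}$. At $x$, the tables $\tilde A_c$ and $\tilde A_{c'}$ are known invertible images of these two tables. Hence $V_u$ has the form (1), and the decoder completes the claim with $\hat p=p$.

A letter $x$ can fail only if $\mathcal Wx$ contains a mismatched letter or one of at most $m$ seeds is zero. The limiting distortion is therefore at most $m/(2Q)+m2^{-Q}\le m/Q$. No index is sent. ∎

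### B. Four Lemmas

For each $Q$ in the given sequence, fix a code of length $n\ge Q$, rate $R+1$ and distortion $o(1)$. Asymptotic notation now refers to $Q\to\infty$. It may depend on the test, on $R$, and on a number $\ell$ of independent copies, which is held fixed as $Q\to\infty$.

Write $h$ and $\iota$ for entropy and mutual information divided by $n\log|\mathbb G|$. For a random set or list $J$, write $\|J\|=E|J|/n$. We say that $W$ *determines* $W'$ if $h(W'|W)=o(1)$.

From now on, $S,M,B,V,C,F$ and similar symbols denote the lists for the whole block. The lists $C$ and $F$ contain the true values of the expressions selected by the decoder. Put $a=\|B\|=\|C\|$ and $b=\|V\|=\|F\|$; the last equality holds because $\pi$ is balanced.

A variable is *light* if it takes $2^{O(nQ)}$ values. Its normalized entropy is $O(1/Q)$. The types, the seeds, the index $T$, the decoder's choices of $\hat p,e,\lambda$, and all sets of letters or slots are light. A bounded number of light variables can be inserted into any entropy or conditioning at a cost of $o(1)$, and we do this without further mention.

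A *form* is an $\mathbb F_q$-linear combination of source symbols. A *table form* involves a single table $S_i$.

**Lemma 1.** *If a list $\Phi$ of forms is specified by a light variable, which may depend on the source, then $h(\Phi)=E[\mathrm{rank}\,\Phi]/n+o(1)$.*

*Proof.* Given its specification, $\Phi$ takes at most $|\mathbb G|^{\mathrm{rank}\,\Phi}$ values. This gives the upper bound. Given also the value of $\Phi$, the source symbols lie in an affine space whose codimension is the rank. These symbols are independent and uniform, so the chain rule gives the lower bound. ∎

**Lemma 2.** *Let $N^*$ be the masks for $\ell$ independent copies of the seeds $\mu$. Let $C^*$ consist of boundedly many forms $\langle G_ce,S_i\rangle$ per letter, with binary vectors $e$ that may depend on everything. Then*
$$h(N^*)=\ell b+o(1),\qquad \iota(C^*;N^*)\le h(C^*)/k+o(1).$$

*Proof.* At one letter there is a bounded number $g$ of mask seeds. They are linearly independent with probability $1-o(1)$.

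Fix bounded integers $r,j$ with $kj>r$. There are at most $(\kappa2^Q)^r$ subspaces of dimension $r$ spanned by vectors $G_ce$. There are at most $q^{jg}$ choices of $j$ independent linear combinations of the mask seeds. These combinations lie in a given such subspace with probability $q^{-j(Q-r)}$. The union bound is $O(2^{Q(r-kj)})=o(1)$.

Thus, with probability $1-o(1)$, every such subspace meets the span of the mask seeds in dimension at most $r/k$. Sum over the letters and apply Lemma 1. ∎

Let $\Phi(\xi)$ be a list of boundedly many table forms per letter. Its coefficients depend on a seed vector $\xi$ and on a variable $\omega$ that includes the source and is independent of $\xi$. Call $\Phi$ *fresh* if, for every fixed $\ell$, the lists obtained from $\ell$ independent copies of $\xi$, with the same $\omega$, have joint entropy $\ell\|\Phi\|-o(1)$. By Lemma 2, the masks are fresh.

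For a set $\mathcal L$ of letters, let $S_{\mathcal L}$ be their tables, and let $\Phi_{\mathcal L^c}$ be the forms on the other tables.

**Lemma 3.** *If $\Phi$ is fresh, $h(W)=O(1)$, and $\xi$ is independent of $(\omega,\mathcal L,W)$, then*
$$h(\Phi_{\mathcal L^c}\mid W,S_{\mathcal L})=\|\Phi_{\mathcal L^c}\|-o(1).$$

*Proof.* By Lemma 1, the $\ell$ copies have expected rank defect $o(n)$. Rank is additive over tables, so the same holds for their forms outside $\mathcal L$. Lemma 1 and subadditivity give
$$\ell\|\Phi_{\mathcal L^c}\|-o(1)\le h(W)+\ell\,h(\Phi_{\mathcal L^c}\mid W,S_{\mathcal L}).$$
Let $Q\to\infty$ and then $\ell\to\infty$. The opposite inequality follows by counting symbols. ∎

Finally, let $f$ be a finite-valued function of independent variables $\theta_j$. Let $\mathsf w_J\ge0$ be the Efron–Stein weights of its indicator vector [23, Ch. 8], so that $\sum_J\mathsf w_J=1$. If $\theta'$ agrees with $\theta$ on $J$ and is drawn independently elsewhere, then
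$$\Pr(f(\theta)=f(\theta'))=\sum_{J'\subseteq J}\mathsf w_{J'}.\tag{2}$$
In particular, $\mathsf w_\emptyset$ is the collision probability of $f$.

**Lemma 4.** *Let $\varepsilon=1-\sum_j\mathsf w_{\{j\}}$. There are a coordinate $j$ and a function $\varphi$ with $\Pr(f(\theta)\ne\varphi(\theta_j))\le54\varepsilon$.*

The proof is given in the Appendix.

### C. Converse

**Step 1: Removing the pads.** We first show that
$$h(C,F\mid B,V)=o(1).\tag{3}$$

Let $\mathcal E$ be the set of letters with zero distortion and $\hat p\ne p$. The pair $(Y^n,T)$ determines the password $P_p$ at every letter, and a second password at every letter of $\mathcal E$. By Lemma 1,
$$Q^2(1+\|\mathcal E\|)-o(1)\le h(Y^n,T)\le Q^2+O(Q).$$
Hence $\|\mathcal E\|=o(1)$. At the other letters with zero distortion, the claims and $\Pi$ give $C$ and $F$. These lists have only $O(1)$ symbols per letter, so $(B,V,\Pi)$ determines $(C,F)$.

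Let $\Theta=(S,M,A,U)$, for which $h(\Theta)=O(Q)$. Let $z=\kappa Q+Q^2$ be the number of symbols of $\Pi$ per letter. The $Q^2$ cyclic shifts of the index vector $p$ are uniform and independent of the source. Together they select every pad and password once. Therefore
$$Q^2\,h(\Pi\mid\Theta,p)\ge Q^2z-h(\Theta),$$
which gives $\iota(\Theta;\Pi)=o(1)$. Since $\Theta$ determines $(B,V,C,F)$, we obtain (3).

**Step 2: The lists $B$ and $C$ determine each other.** Take $\ell$ independent copies of $\mu$, keeping the source and the other seeds fixed. Denote the resulting lists by $N_j,V_j,C_j$. Let $N^*$ and $C^*$ collect the copies, and put $W=(B,V^\circ)$, which is the same in all copies. Then
$$\ell b+(1-1/k)\,h(C^*)\overset{(a)}\le h(C^*,N^*)+o(1)\overset{(b)}\le h(W)+\ell b+o(1),$$
where:

- (a) follows from Lemma 2;
- (b) holds because $(W,N_j)$ determines $C_j$, by (3).

Hence $h(C^*)\le2h(W)+o(1)$. With $\Gamma=(C_1,\dots,C_{\ell-1})$, we get
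$$\begin{aligned}
h(C_\ell|B)&\overset{(a)}\le\iota(C_\ell;V_\ell|B)+o(1)\\
&\le h(C_\ell|\Gamma)+\iota(\Gamma;V_\ell|B)+o(1)\\
&\overset{(b)}\le 2h(W)/\ell+b-h(N_\ell|\Gamma,W)+o(1)\\
&\overset{(c)}\le 2h(W)/\ell+o(1),
\end{aligned}$$
where:

- (a) follows from (3);
- (b) uses the exchangeability of the $C_j$ and the fact that $V_\ell$ has $b$ symbols;
- (c) follows from Lemma 3, since the last copy of $\mu$ is independent of the source, $\Gamma$ and $W$.

As $\ell$ is arbitrary and $h(W)\le a+b+o(1)$, the list $B$ determines $C$. The tags are nonzero, so (G) and Lemma 1 give $h(C)=a+o(1)$. Since $B$ has only $a$ symbols, $C$ also determines $B$.

Let $\omega$ denote the source together with $\mu,\nu,p$. Regard the tags and the two lists as functions $e(\theta),B(\theta),C(\theta)$ of the remaining seeds, with $\omega$ implicit. We have proved that
$$B(\theta)\text{ and }C(\theta)\text{ determine each other whenever }\theta\text{ is uniform and independent of }\omega.\tag{4}$$
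In particular, $S$ determines $B(\theta)$.

**Step 3: Shifting the seeds.** Fix a basis $\beta_1=1,\beta_2,\dots,\beta_k$ of $\mathbb F_q$ over $\mathbb F_2$. We index all slots of all letters by $d$. Let $J$ be a random set of slots, and let $\lambda_d\in\mathbb F_q^Q$ be a random vector for each $d\in J$. Write $\lambda_d=\sum_j\beta_jv_{j,d}$ with binary $v_{j,d}$, and put $v_{j,d}=0$ outside $J$.

Let $\theta^\circ$ be uniform and independent of $(\omega,J,\lambda)$. Then
$$\langle\lambda_d,A_d\rangle=\sum_{j=1}^k\beta_j\big(B_d(\theta^\circ+v_j)+B_d(\theta^\circ)\big).$$
Each $\theta^\circ+v_j$ is uniform and independent of $\omega$. By (4),
$$C(\theta^\circ),C(\theta^\circ+v_1),\dots,C(\theta^\circ+v_k)\ \text{ determine }\ (\langle\lambda_d,A_d\rangle)_{d\in J}.\tag{5}$$

Apply (5) once for each label and color. It shows that $S$ determines all slot terms in (1). Thus $(S,F)$ determines the secrets of all demand units, and $h(F|S)\ge b-o(1)$.

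Since $S$ determines $B$, also $h(F|B)\ge b-o(1)$. By (3), $(B,V)$ determines $F$, and $V$ has only $b$ symbols. Therefore
$$(B,F)\text{ determines }V.\tag{6}$$

**Step 4: The list $C(\theta)$ is fresh.** Again take $\ell$ copies of $\mu$, with resulting lists $F_j$ and masks $N^*$. Now put $W=(B,V^\circ,M)$. By (6), $(W,F_1,\dots,F_\ell)$ determines $N^*$. Lemma 2 gives
$$h(F_1,\dots,F_\ell\mid W)\ge\ell b-h(W)-o(1).$$

For each slot $c$ of each letter, choose a word $w$ with $t(w)=c$ and one demand unit of the check $(w,1,c,c)$. Let $F'$ collect the chosen entries from all $\ell$ copies. The discarded entries have $\ell(b-a)$ symbols, so
$$h(F'|W)\ge\ell a-h(W)-o(1).$$

By (3), $(W,N^*)$ determines $F'$. Each copy contributes one slot term per slot to $F'$. By (5), with a common $\theta^\circ$, the list $F'$ is also determined by $W$ and a collection $C^*$ of $\ell k+1$ lists $C(\cdot)$. Hence
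$$\iota(C^*;N^*)\ge\iota(C^*;N^*|W)-h(W)\ge\ell a-2h(W)-o(1).$$
Lemma 2 now yields
$$h(C^*)\ge k\ell a-2k\,h(W)-o(1).\tag{7}$$

Let $W'$ consist of a fixed number of lists $C(\cdot)$ at further independent seeds. Each seed vector used in $C^*$ is uniform and independent of $(\omega,W')$. Thus, for a new independent $\theta$,
$$h(C^*)\le h(W')+(\ell k+1)\,h(C(\theta)|W').$$
Combine this with (7), and let $Q\to\infty$ and then $\ell\to\infty$. We obtain $h(C(\theta)|W')\ge a-o(1)$. By the chain rule, $C(\theta)$ is fresh.

**Step 5: Each slot holds one table.** Let $J$ be a random set of slots, with $\theta$ independent of $(\omega,J)$. Obtain $\theta'$ by redrawing the seeds in $J$. By (4),
$$h(C(\theta')|C(\theta))\le h(B(\theta')|B(\theta))+o(1)\le\|J\|+o(1).$$
Distinct nonzero binary vectors are linearly independent. By (G) and Lemma 1, the left side therefore counts the changed tags, up to $o(1)$. Thus
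$$\|\{d:e_d(\theta')\ne e_d(\theta)\}\|\le\|J\|+o(1).\tag{8}$$

For fixed $\omega$, let $\mathsf w_\emptyset^d$ and $\varepsilon_d$ be the quantities of Lemma 4 for the function $e_d$. Freshness with two copies gives $E\sum_d\mathsf w_\emptyset^d=o(n)$.

If $J$ is a uniformly random set of slots, (2) shows that $e_d$ changes with probability
$$1-\sum_{J'}2^{-|J'|}\mathsf w^d_{J'}\ \ge\ \tfrac12+\tfrac14\varepsilon_d-\tfrac34\mathsf w_\emptyset^d .$$
By (8), $E\sum_d\varepsilon_d=o(n)$. Lemma 4 gives a map $\rho$ from slots to slots and functions $\varphi_d$, all depending on $\omega$, such that
$$\|\{d:e_d(\theta)\ne\varphi_d(\theta_{\rho(d)})\}\|=o(1).\tag{9}$$

Now let $J$ be the set of slots with at least two preimages under $\rho$. By (9) and the small collision probabilities, redrawing $J$ changes all but $o(n)$ of the tags in $\rho^{-1}(J)$, in expectation. Since $|\rho^{-1}(J)|\ge2|J|$, (8) forces $\|\rho^{-1}(J)\|=o(1)$. We may therefore modify $\rho$ into a bijection without affecting (9).

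Define $\tau(\rho(d))$ to be the letter to which the slot $d$ belongs. For a slot $c$ of letter $i$ we also write $\tau(i,c)$, and for the root we put $\tau(i,t_i(1))=i$. Each letter occurs at most $m$ times as a value of $\tau$.

Let $\mathcal L$ be any set of letters determined by $\omega$. The map $\tau$ has two properties.

**(P1)** *For $\lambda$ and $\theta^\circ$ as in Step 3, the pair $(S_{\mathcal L},C(\theta^\circ))$ determines the terms $\langle\lambda_d,A_d\rangle$ with $\tau(d)\in\mathcal L$.*

Indeed, take $J$ to be these slots in (5). By (9), the shifts change only $o(n)$ tags at letters outside $\mathcal L$, in expectation. The forms at letters in $\mathcal L$ are determined by $S_{\mathcal L}$.

**(P2)** *Let $h(W)=O(1)$, and let $\theta$ be uniform and independent of $(\omega,W)$. If $J$ is determined by $\omega$ and $\tau(J)\subseteq\mathcal L^c$, then $h(B_J(\theta)\mid W,S_{\mathcal L})=\|J\|-o(1)$.*

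To see this, add $C(\theta^\circ)$ to the conditioning, with a new independent $\theta^\circ$. By (P1), the entries $B_d(\theta)$ with $\tau(d)\in\mathcal L$ are then determined. By (4), the remaining entries determine $C_{\mathcal L^c}(\theta)$. This list has full conditional entropy, by Step 4 and Lemma 3. Since $\rho$ is a bijection, its length equals the number of remaining entries. These entries therefore have full conditional entropy, and so does every sublist.

**Step 6: Supply must cover demand on every set.** The *image* of a unit with colors $c,c'$ at letter $i$ is the set $\{\tau(i,c),\tau(i,c')\}$. Let $\mathrm{dem}(\mathcal L)$ and $\mathrm{sup}(\mathcal L)$ count the demand and supply units whose images are contained in $\mathcal L$. We claim that
$$E\max_{\mathcal L}\big[\mathrm{dem}(\mathcal L)-\mathrm{sup}(\mathcal L)\big]=o(n).\tag{10}$$

Let $\mathcal L$ be a maximizer, which is a function of $\omega$. Transmit the same source sequence again with new independent seeds, and let $B,V,F$ refer to this second transmission. Let $\theta^\circ$ be independent of everything else, and put $\Sigma=(S_{\mathcal L},C(\theta^\circ),B)$. Let $M_{\rm in}$ be the secrets of the demand units counted by $\mathrm{dem}(\mathcal L)$. Then
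$$\begin{aligned}
E\,\mathrm{dem}(\mathcal L)/n&\overset{(a)}\le h(M_{\rm in}|\Sigma)+o(1)\\
&\overset{(b)}\le\iota(M;V|\Sigma)+o(1)\\
&\le b-h(V|\Sigma,M,U)+o(1)\\
&\overset{(c)}\le E\,\mathrm{sup}(\mathcal L)/n+o(1),
\end{aligned}$$
where:

- (a) follows from Lemma 1, because $S$ determines $\Sigma$;
- (b) holds because $(\Sigma,V)$ determines $M_{\rm in}$, by (3), (1) and (P1);
- (c) holds because the outputs of the supply units not counted by $\mathrm{sup}(\mathcal L)$ have full conditional entropy, as we now verify.

First consider such units at letters in $\mathcal L$. Their checks are thick, and their slots satisfy $\tau(d)\notin\mathcal L$. Given $(S_{\mathcal L},U)$, their outputs are equivalent to the terms $\langle\nu_u,A_d\rangle$.

Use the chain rule over the bounded set of labels. For one label, write $\nu_u=\sum_j\beta_jv_j$. Condition also on the slot terms of the other labels and on the terms $\langle v_j,A_d\rangle$ with $j\ge2$. This adds only $O(1)$ entropy and does not involve $v_1$. The remaining terms $\langle v_1,A_d\rangle$ have independent uniform binary seeds, so (P2) gives them full entropy.

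Next consider the units at letters outside $\mathcal L$. Condition also on $V^\circ$, which together with $S_{\mathcal L}$ determines the outputs just treated. The masks outside $\mathcal L$ have full conditional entropy by Lemma 3. This proves (c), and hence (10).

**Step 7: Extracting a permutation model.** Fix a realization $\omega$ for which the maximum in (10) is $o(n)$ and the empirical type distribution is within $o(1)$ of $\pi_Q$. For each check, the numbers of supplying and demanding letters then differ by $o(n)$.

For a set $\mathcal Q$ of one or two letters, let $d_r(\mathcal Q)$ and $s_r(\mathcal Q)$ count the letters that demand and supply check $r$ with image exactly $\mathcal Q$. These counts are at most $m$. They are therefore the base-$(m+1)$ digits of
$$d(\mathcal Q)=\sum_rK_rd_r(\mathcal Q),\qquad s(\mathcal Q)=\sum_rK_rs_r(\mathcal Q).$$
Join two letters if they form the image of a unit. This graph has bounded degree.

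We begin with singletons. Let $d^{\rm thin}(j)$ and $s^{\rm thin}(j)$ be the contributions of the thin checks to $d(\{j\})$ and $s(\{j\})$. The thin checks occupy the leading digits, so $d^{\rm thin}(j)>s^{\rm thin}(j)$ implies $d(\{j\})>s(\{j\})$.

A constant fraction of the letters with this property form an independent set $\mathcal L$. For this set, $\mathrm{dem}(\mathcal L)-\mathrm{sup}(\mathcal L)\ge|\mathcal L|$, so there are only $o(n)$ such letters. The totals of $d^{\rm thin}$ and $s^{\rm thin}$ differ by $o(n)$. Hence, for all but $o(n)$ letters $j$,
$$d_r(\{j\})=s_r(\{j\})\quad\text{for every thin }r.\tag{11}$$

Suppose that $\tau(i,c)=j$ and that $j$ satisfies (11). Choose $w$ with $t_i(w)=c$. Then $i$ demands $(w,1,c,c)$ with image $\{j\}$, and only $j$ can supply a thin check with this image. Thus, for all but $o(n)$ letters $i$,
$$\text{the letter }\tau(i,c)\text{ has root color }c,\quad\text{for every }c\in t_i(\mathcal W).\tag{12}$$
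It follows that all but $o(n)$ units of thick checks have two-element images. With (11), this gives $d(\{j\})=s(\{j\})$ for all but $o(n)$ letters.

Now consider the pairs $\mathcal Q$ with $d(\mathcal Q)>s(\mathcal Q)$. Discard the $o(n)$ pairs that contain a letter with $d(\{j\})\ne s(\{j\})$. A constant fraction of the others are disjoint and have no edges between them. Taking their union as $\mathcal L$ shows that there are only $o(n)$ such pairs. Comparing totals and then digits, we obtain
$$d_r(\mathcal Q)=s_r(\mathcal Q)\quad\text{for every thick }r\tag{13}$$
for all but $o(n)$ pairs.

Put $\tau_w(i)=\tau(i,t_i(w))$. Fix $w$ and $s$ with $w,sw\in\mathcal W$. By (11)–(13), for all but $o(n)$ letters $i$ there is a letter $j$ with
$$(t_j(1),t_j(s))=(t_i(w),t_i(sw)),\qquad\{j,\tau_s(j)\}=\{\tau_w(i),\tau_{sw}(i)\}.$$
If the two colors are equal, both sets are singletons. Otherwise, (12) identifies $j$ as $\tau_w(i)$. In both cases,
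$$\tau_{sw}(i)=\tau_s(\tau_w(i)).\tag{14}$$

Taking $w=s^{-1}$ in (14) shows that $\tau_s$ and $\tau_{s^{-1}}$ are inverse to each other outside $o(n)$ letters. Changing $o(n)$ values, we obtain a permutation for each generator, and hence a model on the set of letters.

Every $\tau_w$ is at most $m$-to-one. By (14) and induction on the length of $w$, we have $wi=\tau_w(i)$ for all $w\in\mathcal W$ and all but $o(n)$ letters $i$. By (12), apart from $o(n)$ letters, $\tau_w(i)=i$ exactly when $t_i(w)=t_i(1)$.

The model therefore has value $\mathrm{sc}(\pi_Q)-o(1)$, and $\mathrm{val}\ge\limsup\mathrm{sc}(\pi_Q)$. ∎

## VII. Conclusions and Future Work

We have shown that lossy source coding with actions at the encoder has no computable characterization, and that the same is true of state estimation with noncausal state information. Moving the actions to the decoder, or requiring lossless reconstruction, restores a single-letter solution [2]. The reason for the difference is that the encoder can make different time indices serve one another, and a distortion measure can force it to do so according to an undecidable pattern.

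Two questions remain open. Our alphabets grow with the test, so the theorem does not exclude a formula for binary or other fixed small alphabets. The proof also uses a distortion measure that lets the decoder choose what to learn about each letter. It therefore does not settle the lossless version of the helper problem in [3].

## Appendix: Proof of Lemma 4

Fix a set $J$ of coordinates and write $\theta=(u,v)$, where $u$ is the part in $J$. Let $(u',v')$ be an independent copy, and define
$$p_1=\Pr\big(f(u,v')=f(u,v)\mid u,v\big),\qquad p_2=\Pr\big(f(u',v)=f(u,v)\mid u,v\big).$$
The two events are independent given $(u,v)$. Together they imply $f(u,v')=f(u',v)$, a collision of independent samples. Thus $E\,p_1p_2\le\mathsf w_\emptyset\le\varepsilon$. By (2), $E(1-p_1-p_2)\le\varepsilon$.

For $i=1,2$,
$$p_i(1-p_i)\le p_1p_2+(1-p_1)(1-p_2)=2p_1p_2+(1-p_1-p_2),$$
so $E\,p_i(1-p_i)\le3\varepsilon$.

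Let $\alpha_1=E[p_1|u]$ and $\alpha_2=E[p_2|v]$. Since $\alpha_1=\sum_y\Pr(f=y|u)^2\ge p_1^2$, we have
$$E|p_1-\alpha_1|=2E(p_1-\alpha_1)^+\le6\varepsilon,$$
and likewise for $\alpha_2$. The variables $\alpha_1$ and $\alpha_2$ are independent. Hence, by (2),
$$\sum_{i\in J,\,j\notin J}\mathsf w_{\{i\}}\mathsf w_{\{j\}}\le E\alpha_1\,E\alpha_2\le E\,p_1p_2+12\varepsilon\le13\varepsilon .$$

Averaging over a uniformly random $J$ gives $(1-\varepsilon)^2-\sum_j\mathsf w_{\{j\}}^2\le52\varepsilon$. Therefore $\mathsf w_{\{j\}}\ge1-54\varepsilon$ for some $j$. Let $\varphi(\theta_j)$ be a most likely value of $f$ given $\theta_j$. Then
$$\Pr(f=\varphi(\theta_j))\ge E\sum_y\Pr(f=y|\theta_j)^2\ge\mathsf w_{\{j\}}\ge1-54\varepsilon .\qquad∎$$

## References

[1] A. D. Wyner and J. Ziv, "The rate-distortion function for source coding with side information at the decoder," *IEEE Trans. Inf. Theory*, vol. 22, 1976.

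[2] H. H. Permuter and T. Weissman, "Source coding with a side information 'vending machine'," *IEEE Trans. Inf. Theory*, vol. 57, 2011.

[3] O. Sabag, H. H. Permuter and A. Cohen, "Lossless coding of correlated sources with actions," arXiv:1404.3997.

[4] Y.-K. Chia, H. Asnani and T. Weissman, "Multi-terminal source coding with action dependent side information," arXiv:1110.6916.

[5] A. Sutivong, M. Chiang, T. M. Cover and Y.-H. Kim, "Channel capacity and state estimation for state-dependent Gaussian channels," *IEEE Trans. Inf. Theory*, vol. 51, 2005.

[6] Y.-H. Kim, A. Sutivong and T. M. Cover, "State amplification," *IEEE Trans. Inf. Theory*, vol. 54, 2008.

[7] C. Choudhuri, Y.-H. Kim and U. Mitra, "Causal state communication," *IEEE Trans. Inf. Theory*, vol. 59, 2013.

[8] P. Minero, S. H. Lim and Y.-H. Kim, "A unified approach to hybrid coding," *IEEE Trans. Inf. Theory*, vol. 61, 2015.

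[9] J. Körner, "The concept of single-letterization in information theory," in *Open Problems in Communication and Computation*, Springer, 1987.

[10] C. T. Li, "First-order theory of probabilistic independence and single-letter characterizations of capacity regions," arXiv:2108.07324.

[11] D. Elkouss and D. Pérez-García, "Memory effects can make the transmission capability of a communication channel uncomputable," *Nature Communications*, vol. 9, 2018.

[12] M. Agarwal, "Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels," arXiv:1804.05977.

[13] C. T. Li, "Undecidability of network coding, conditional information inequalities, and conditional independence implication," *IEEE Trans. Inf. Theory*, vol. 69, 2023.

[14] G. Yashfe, "On the recognition problem for limits of entropy functions," arXiv:2509.06302.

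[15] M. Huang, Y. Liu and Y. Liu, "Sub-optimality of Marton's inner bound for the two-receiver broadcast channel," arXiv:2608.19869.

[16] C. Brolin, J. Chen and Y. Liu, "On the tightness of the Zhang–Berger region for two-description coding," arXiv:2612.16425.

[17] L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, "The Aldous–Lyons conjecture I: Subgroup tests," arXiv:2408.00110.

[18] L. Bowen, M. Chapman and T. Vidick, "The Aldous–Lyons conjecture II: Undecidability," arXiv:2501.00173.

[19] Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, "MIP\*=RE," arXiv:2001.04383.

[20] M. Blum, M. Luby and R. Rubinfeld, "Self-testing/correcting with applications to numerical problems," *J. Comput. Syst. Sci.*, vol. 47, 1993.

[21] E. Friedgut, G. Kalai and A. Naor, "Boolean functions whose Fourier transform is concentrated on the first two levels," *Adv. Appl. Math.*, vol. 29, 2002.

[22] U. Maurer, "Conditionally-perfect secrecy and a provably-secure randomized cipher," *J. Cryptology*, vol. 5, 1992.

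[23] R. O'Donnell, *Analysis of Boolean Functions*, Cambridge University Press, 2014.
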